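\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\C}{\mathscr C}
\newcommand{\Cloc}{\mathscr C_{\mathrm{loc}}}
\newcommand{\Lcr}{\mathcal L_{\mathrm{cr}}}
\newcommand{\mucr}{\mu_{\mathrm{cr}}}
\newcommand{\Fcr}{F_{\mathrm{cr}}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\title[Solitary waves with arbitrary stable stratification]{Large-amplitude and limiting solitary waves in water with arbitrary stable stratification}
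\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a global curve of two-dimensional solitary gravity waves with a free surface for every positive monotone upstream density and every bounded measurable unidirectional current. The curve starts at the critical laminar flow and approaches horizontal stagnation. The Froude number, amplitude and velocity stay bounded along the whole curve. If the current is continuous almost everywhere, the waves converge along subsequences to a weak solitary wave that attains horizontal stagnation.

The estimates rest on a first-order elliptic system for the pressure and the flow angle, which contains no derivative of the density or of the current.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The density of sea water often changes across thin layers, sometimes in a staircase of many steps, and the current can change just as abruptly. It is therefore natural to ask for a theory of large waves that is insensitive to the fine structure of the background flow.

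For homogeneous irrotational water, Amick and Toland \cite{ATo} constructed a global family of solitary waves, and a wave of extreme form as its limit. Wheeler \cite{W13} obtained large solitary waves with vorticity. Amick \cite{Am} and Amick--Turner \cite{ATu} treated stratified flow in a channel with a uniform current. With a free surface and a general current, Chen, Walsh and Wheeler \cite{CWW} found a curve of waves approaching horizontal stagnation when the density and current are $C^{2+\alpha}$. Akers and Walsh \cite{AW} allowed discontinuous vorticity at constant density. Sinambela \cite{Si} allowed finitely many jumps in the density and current, assuming $C^{8+\alpha}$ regularity between them. He conjectured that $C^{2+\alpha}$ suffices, and expected that the current could be taken Lipschitz in each layer. Rough densities have been considered for small periodic waves \cite{CW,EKLM}. Recent global results concern periodic waves with a density jump \cite{FMW} and homogeneous solitary waves with general vorticity \cite{CWZ}.

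The theorems of \cite{CWW,Si} do not produce a wave at the end of the curve. Their bounds on the Froude number degenerate at stagnation, so the waves could a priori become infinitely fast and tall. Even at constant density, the uniform bound of \cite{W15} requires a restriction on the current. Limiting waves have been studied for homogeneous rotational flow \cite{Va,KL} and for fronts between two irrotational layers in a channel \cite{CWW25}.

In this paper we remove all regularity assumptions on the background flow, bound the entire curve, and construct a limiting wave.

\subsection{Governing equation}
In a frame moving with the wave speed $c$, the water occupies $\Omega=\{-d<y<\eta(x)\}$. It has density $\varrho$, pressure $P$ and relative velocity $\mathbf q=(u-c,v)$. We extend $\varrho$ and $\mathbf q$ by zero outside $\Omega$. A \emph{weak solution} has $\varrho$ and $\mathbf q$ bounded, has $P$ continuous on $\{y\ge-d\}$ and equal to $P_{\rm atm}$ on $\{y\ge\eta(x)\}$, and satisfies
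\begin{equation}\label{euler}
\begin{aligned}
\nabla\cdot\mathbf q=\nabla\cdot(\varrho\mathbf q)&=0&&\text{in }\mathcal D'(\R^2),\\
\nabla\cdot(\varrho\,\mathbf q\otimes\mathbf q)+\nabla P&=-g\varrho\,\mathbf e_2&&\text{in }\mathcal D'(\{y>-d\}).
\end{aligned}
\end{equation}
For piecewise smooth flows this is the steady Euler system with the usual kinematic and dynamic conditions on the bed, the surface and each interface.

As in \cite{CWW,Si}, we prescribe the upstream density $\mathring\varrho(y)$ and the current $\mathring u(y)=c-Fu^*(y)$, where $F>0$ is the \emph{Froude number}. Our standing assumption on $(-d,0)$ is that
\begin{equation}\label{H}
\begin{gathered}
\mathring\varrho\text{ is nonincreasing},\qquad u^*\text{ is measurable},\\
\text{and both are bounded above and below by positive constants.}
\end{gathered}
\end{equation}
A \emph{solitary wave} is a solution with $\essinf(c-u)>0$ whose streamlines are graphs, along which the flow tends uniformly to the upstream state as $|x|\to\infty$. The precise class is given in Section~\ref{sec:height}; it contains the classical waves of \cite{CWW,Si}. We call a wave \emph{monotone} if its streamlines are even in $x$ and nonincreasing for $x>0$. It is \emph{supercritical} if $F>\Fcr$, where $\Fcr$ is defined in Section~\ref{sec:SL}. A constant is \emph{universal} if it depends only on the ratio $\sup\mathring\varrho/\inf\mathring\varrho$ and on upper and lower bounds for $u^*/\sqrt{gd}$.

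\subsection{Statement of results}

\begin{theorem}[Large-amplitude solitary waves]\label{thm:main}
Fix $c,d,g>0$ and profiles satisfying \eqref{H}. There is a continuous curve
\[
\C=\{(\varrho(s),u(s),v(s),P(s),\eta(s),F(s)):0<s<\infty\}
\]
of solitary waves with the following properties.
\begin{enumerate}[label=\normalfont(\alph*)]
\item \textup{(Stagnation limit)} $\essinf_{\Omega(s)}(c-u(s))\to0$ as $s\to\infty$.
\item \textup{(Critical laminar flow)} As $s\to0$, the waves tend to the upstream flow with $F=\Fcr$.
\item \textup{(Symmetry and monotonicity)} Every wave is supercritical and monotone. Each streamline above the bed has strictly negative slope for $x>0$.
\item \textup{(Uniform bounds)} There is a universal $C$ such that, for all $s$,
\[
F(s)\le C,\qquad |u(s)-c|+|v(s)|\le C\sqrt{gd},
\]
and every streamline lies at most $Cd(1+|x|/d)^{-1/3}$ above its upstream height.
\item \textup{(Regularity)} Every streamline is $C^\infty$. Suppose that $\mathring\varrho$ and $u^*$ agree on $(y_1,y_2)$ with functions in $C^{k,\alpha}([y_1,y_2])$, where $k\ge0$ and $0<\alpha\le1$. Then $u,v\in C^{k,\alpha}$ and $P\in C^{k+1,\alpha}$ up to the boundary of the corresponding fluid layer.
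\end{enumerate}
\end{theorem}

\begin{theorem}[Limiting wave]\label{thm:limit}
Assume also that $u^*$ is continuous almost everywhere. Every sequence $s_n\to\infty$ has a subsequence along which $F(s_n)$ converges, $\eta(s_n)$ converges pointwise, $P(s_n)$ converges uniformly, and $\varrho(s_n),\mathbf q(s_n)$ converge almost everywhere. The limit is a symmetric weak solution of \eqref{euler} with $\Fcr<F<\infty$ and
\[
\essinf_\Omega\,(c-u)=0.
\]
It obeys the bounds on $F$, $\mathbf q$ and $\eta$ in Theorem~\ref{thm:main}(d), and $\eta\ge0$ is nonincreasing in $|x|$. Its translates by $x_0$ converge in $L^1_\loc$ to the upstream flow as $|x_0|\to\infty$.
\end{theorem}

\begin{remark}
\begin{enumerate}[label=\normalfont(\roman*)]
\item Continuity of $\C$ refers to the height function, in the space $X$ of Section~\ref{sec:spaces} and in the layerwise H\"older norms corresponding to (e). In $X$ the curve has local real-analytic parameterizations.
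\item Theorem~\ref{thm:main} contains \cite[Theorem 1.1]{Si} and proves both statements anticipated in \cite[Remark 1.2(ii)]{Si}. It allows infinitely many density jumps and vortex sheets. To our knowledge, part (d) and Theorem~\ref{thm:limit} are new even for smooth stratification.
\item We do not determine the shape of the singularity. The limiting wave may have a point where the whole relative velocity vanishes, or a streamline may become vertical.
\end{enumerate}
\end{remark}

The bounds on speed and amplitude are not special to $\C$.

\begin{theorem}[A priori bounds]\label{thm:bounds}
Let $F_0>0$. Every solitary wave with $F\ge F_0$ satisfies $|\mathbf q|\le CF\sqrt{gd}$. If it is nontrivial and monotone, then also $F\le C$ and $\eta\le Cd$. Here $C$ depends only on $F_0$ and universal constants.
\end{theorem}

The velocity bound of \cite{CWW} involves derivatives of the profiles, and that of \cite{Si} involves the distance from stagnation. Neither enters here. For constant density and smooth vorticity every solitary wave is monotone after a translation \cite{KLW}. In that setting Theorem~\ref{thm:bounds} bounds $F$ without the restriction on the current made in \cite{W15}.

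\subsection{Plan of the paper}
Section~\ref{sec:form} gives a weak height formulation, in the spirit of \cite{Tu,ATu}, and the system for the pressure and flow angle. At constant density this system yields the elliptic equation for the angle used by Hamel and Nadirashvili \cite{HN}. In Section~\ref{sec:lin} we develop the linear theory. As for laminates \cite{CKV}, we differentiate only along the layers and recover the normal derivative from the flux.

Section~\ref{sec:qual} contains the a priori estimates. Bounding the velocity through the pressure goes back to \cite{Va,CWW}; we replace their maximum principle by De Giorgi iteration. A momentum balance localized in height then bounds $F$. Small waves are built in Section~\ref{sec:small} by a long-wave contraction argument of the type introduced in \cite{FH}. In Section~\ref{sec:large} we continue them with the global bifurcation theorem of \cite{CWW} and pass to the limit. Appendix~\ref{app} states the quoted results.

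\section{Formulation}\label{sec:form}

\subsection{Non-dimensionalization}
We measure lengths in units of $d$ and heights from the bed, so that now $\Omega=\{0<y<\eta(x)\}$. Density is measured in units of $\varrho_0=\mathring\varrho(0^-)$, and $P-P_{\rm atm}$ in units of $\varrho_0F^2gd$. The velocity is $\bu=(\bu_1,\bu_2)=-\mathbf q/(F\sqrt{gd})$. Then \eqref{euler} holds for $\bu$, with $g$ replaced by $\mu=1/F^2$ and $P_{\rm atm}$ by $0$. For $0<z<1$ set
\[
\rho(z)=\frac{\mathring\varrho(d(z-1))}{\varrho_0},\qquad U(z)=\frac{u^*(d(z-1))}{\sqrt{gd}},\qquad\kappa=\rho U^2,\qquad\mathring P(z)=\mu\int_z^1\rho .
\]
Thus $1=\rho(1^-)\le\rho\le\rho_1$ and $0<\kappa_0\le\kappa\le\kappa_1$, with universal $\rho_1,\kappa_0,\kappa_1$.

\subsection{Height function formulation}\label{sec:height}
Let $y=h(x,z)=z+w(x,z)$ be the streamline with upstream height $z$, where $(x,z)\in R=\R\times(0,1)$. Conservation of mass and volume, and Bernoulli's law, prescribe
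\begin{gather}
\varrho=\rho(z),\qquad\bu=\frac{U(z)}{h_z}(1,h_x),\qquad\Lambda:=\varrho|\bu|^2=\kappa\,\frac{1+h_x^2}{h_z^2},\label{vel}\\
\Lambda+2P=\kappa+2\mathring P(z)-2\mu\rho w.\label{bern}
\end{gather}
Let $\nu=-d\rho+\delta_1$. This is a positive measure on $(0,1]$ with $\nu((z,1])=\rho(z)$ a.e. For $\phi,\zeta\in H^1(0,1)$ with $\zeta(0)=0$,
\[
M\phi(z):=\int_{(z,1]}\phi\,d\nu=\rho\phi+\int_z^1\rho\phi_z,\qquad
\int\phi\zeta\,d\nu=\int_0^1M\phi\,\zeta_z=\int_0^1\rho\,(\phi\zeta)_z .
\]
The function $f(\xi)=|\xi|^2/(2(1+\xi_2))$ has positive definite Hessian $f''$ on $\{\xi_2>-1\}$, and $f''(0)=I$. Its gradient $f'=(f_1,f_2)$ is
\begin{equation}\label{f}
f_1=\frac{\xi_1}{1+\xi_2},\qquad f_2=\frac12-\frac{1+\xi_1^2}{2(1+\xi_2)^2}=\xi_2-\frac{\xi_1^2+(3+2\xi_2)\xi_2^2}{2(1+\xi_2)^2}.
\end{equation}
Put $V=\{\zeta\in H^1(R):\zeta(\cdot,0)=0\}$. The \emph{height equation} is
\begin{equation}\label{height}
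\iint\kappa f'(\nabla w)\cdot\nabla\zeta\,dz\,dx=\mu\iint w\zeta\,d\nu\,dx\qquad\text{for all }\zeta\in V\text{ of bounded support}.
\end{equation}
For piecewise smooth profiles this is the transmission problem of \cite{Si}, with the streamlines relabeled. A \emph{solitary wave} is a solution $w\in W^{1,\infty}(R)$ with $w(\cdot,0)=0$, $\inf h_z>0$, $w_x\in H^1_\loc(\overline R)$, and $\nabla w\to0$ uniformly as $|x|\to\infty$. Infima and suprema are essential ones throughout.

With $\tau=\kappa f_2(\nabla w)-\mu Mw$, equation \eqref{height} reads
\begin{equation}\label{tau}
\partial_x(\kappa f_1(\nabla w))+\tau_z=0\ \text{ in }R,\qquad\tau(\cdot,1)=0.
\end{equation}
Since $P=\tau+\mu\int_z^1\rho h_z$, we have $P\in H^1_\loc(\overline R)$, $P(\cdot,1)=0$ and
\begin{equation}\label{vert}
\partial_x(\kappa h_x/h_z)+P_z+\mu\rho h_z=0.
\end{equation}

\subsection{Flow angle and flow force}
Let $\theta=\arctan h_x$. We identify functions on $R$ and on $\Omega$ through the bi-Lipschitz map $(x,z)\mapsto(x,h)$. The physical gradient is $D=(\partial_1,\partial_2)$, where $\partial_1=\partial_x-(h_x/h_z)\partial_z$ and $\partial_2=h_z^{-1}\partial_z$. Direct calculation gives
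\[
\partial_x(\kappa h_x/h_z)=h_z\Lambda\,\partial_1\theta,\qquad\kappa h_{xz}/h_z^3=\Lambda\,\partial_2\theta.
\]
Combining these with \eqref{vert} and the $x$-derivative of \eqref{bern}, we obtain
\begin{equation}\label{CR}
\partial_1P=\Lambda\,\partial_2\theta,\qquad\partial_2P+\mu\varrho=-\Lambda\,\partial_1\theta.
\end{equation}
The first equation can be rewritten as
\begin{equation}\label{horiz}
\partial_x(\kappa/h_z+Ph_z)=\partial_z(Ph_x).
\end{equation}
Equations \eqref{horiz} and \eqref{vert} are the two momentum equations in \eqref{euler}, pulled back to $R$. The other two equations hold because $\bu$ and $\varrho\bu$ have stream functions $\int_0^zU$ and $\int_0^z\rho U$.

We pair \eqref{CR} with the following identity. Let $a,b\in H^1_\loc(\overline\Omega)$, with $a=0$ on the bed, $b=0$ on the surface, and one of them of bounded support. Then
\begin{equation}\label{jac}
\int_\Omega(\partial_1a\,\partial_2b-\partial_2a\,\partial_1b)=0.
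\end{equation}
Indeed, the integral is invariant under the change of variables, and on $R$ the identity follows by smooth approximation.

Conservation of the flow force takes the form
\begin{equation}\label{ff}
\int_0^1\kappa\,\frac{w_z^2-w_x^2}{h_z}\,dz=\mu\int w^2\,d\nu\qquad\text{for every }x.
\end{equation}
To see this, note that $x\mapsto\nabla w(x,\cdot)$ lies in $H^1_\loc(\R;L^2(0,1))$. By \eqref{tau}, the difference of the two sides has derivative $2\int_0^1(\tau w_x)_z\,dz=0$, and it vanishes at infinity.

\subsection{Function spaces and the operator equation}\label{sec:spaces}
Let $\cA$ consist of all $\varphi\in L^\infty(R)$ with $\varphi,\varphi_x,\varphi_{xx}\in L^2(R)$ and $\varphi\to0$ uniformly as $|x|\to\infty$. Its norm is $\|\varphi\|_\infty+\sum_{j\le2}\|\partial_x^j\varphi\|_2$. Integration by parts gives
\begin{equation}\label{GN}
\|\varphi_x\|_4^2\le3\|\varphi\|_\infty\|\varphi_{xx}\|_2 .
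\end{equation}
So $\cA$ is a Banach algebra. It is stable under multiplication by bounded functions of $z$, and under composition with smooth functions vanishing at $0$. Define
\[
X=\{w\in V:\nabla w\in\cA^2\},\qquad Y=\Big\{\zeta\mapsto\iint G\cdot\nabla\zeta\ :\ G\in\cA^2\Big\}\subset V^*,
\]
where $\|w\|_X=\|\nabla w\|_\cA$ and $Y$ has the quotient norm. A subscript $\rm e$ denotes the subspace of even elements. We write $\nu\phi$ for the functional $\zeta\mapsto\iint\phi\zeta\,d\nu\,dx$, which is represented by $G=(0,M\phi)$.

Let $\cF(w,\mu)\in Y$ be the difference of the two sides of \eqref{height}. Inversion in $\R\oplus\cA$ is analytic, so $\cF$ is real analytic on $\{w\in X:\inf h_z>0\}\times\R$. It preserves evenness, and its zeros are solitary waves. By a \emph{solution in $X$} we mean such a zero.

\section{Linearized operators}\label{sec:lin}

\subsection{A Sturm--Liouville type problem}\label{sec:SL}
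Define
\[
\frac1{\Fcr^2}=\mucr:=\inf\Big\{\int_0^1\kappa\phi_z^2\,dz\ :\ \phi\in H^1(0,1),\ \phi(0)=0,\ \int\phi^2\,d\nu=1\Big\},
\]
and put $Q(\phi)=\int\kappa\phi_z^2\,dz-\mucr\int\phi^2\,d\nu\ge0$. Testing with a multiple of $z$ shows that $\mucr\le\kappa_1$.

\begin{lemma}\label{lem:SL}
We have $\mucr>0$. The null space of $Q$ is spanned by a function $\Phi$ with $\int\kappa\Phi^2=1$, whose derivative is bounded above and below by positive constants. If $\phi(0)=0$ and $\int\kappa\Phi\phi=0$, then $Q(\phi)\gtrsim\int\phi_z^2$.
\end{lemma}
\begin{proof}
The infimum is attained, because $H^1(0,1)$ embeds compactly in $C[0,1]$. If $\phi$ is a minimizer, so is $|\phi|$. Its Euler equation $\kappa|\phi|_z=\mucr M|\phi|$ shows that $|\phi|$ is nondecreasing. Hence $\phi(1)\ne0$ for every minimizer, and the null space is one-dimensional. Moreover $\Phi(1)\le M\Phi\le\rho_1\Phi(1)$, which gives the bounds on $\Phi'$. If the last claim failed, the same compactness would produce a minimizer orthogonal to $\Phi$.
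\end{proof}

For a symmetric matrix field $A$, let $\langle\cL_A\phi,\zeta\rangle=\iint A\nabla\phi\cdot\nabla\zeta$. Then $\cF_w(w,\mu)=\cL_A-\mu\nu$ with $A=\kappa f''(\nabla w)$. The definition of $\mucr$ has the following consequence. If $\mu<\mucr$, then on any vertical line where $|A-\kappa I|$ is small enough in terms of $\mucr-\mu$,
\begin{equation}\label{tail}
\int_0^1A\nabla\phi\cdot\nabla\phi\,dz-\mu\int\phi^2\,d\nu\gtrsim\int_0^1|\nabla\phi|^2\,dz\qquad(\phi\in V).
\end{equation}

\subsection{Fredholm property}

\begin{lemma}\label{lem:lin}
Let $\cL=\cL_A+T$, where $A-\kappa I\in\cA^{2\times2}$, $A$ is uniformly positive definite, and $T:X\to Y$ is linear with $\|T\phi\|_Y\lesssim\sup_z\|\phi(\cdot,z)\|_{H^2(\R)}$. Then
\begin{equation}\label{apriori}
\|\phi\|_X\le C(\|\cL\phi\|_Y+\|\nabla\phi\|_2)\qquad(\phi\in X),
\end{equation}
where $C$ depends only on the bounds just listed. If $\cL$ is coercive, that is, $\langle\cL\phi,\phi\rangle\gtrsim\|\nabla\phi\|_2^2$, then $\cL:X\to Y$ is an isomorphism.
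\end{lemma}
\begin{proof}
First let $T=0$, and let $G$ represent $\cL_A\phi$. The field $W=A\nabla\phi-G$ satisfies $\partial_zW_2=-\partial_xW_1$ and $W_2(\cdot,1)=0$. Put $n_0=\|G\|_\cA+\|\nabla\phi\|_2$ and $n_1=n_0+\|\nabla\phi\|_\infty$. Differentiate the equation twice in $x$ and test with $\phi_{xx}$. By \eqref{GN},
\[
\|\nabla\phi_{xx}\|_2\lesssim\|G_{xx}\|_2+\|A_{xx}\|_2\|\nabla\phi\|_\infty+\|A_x\|_4\|\nabla\phi_x\|_4\lesssim n_1+n_1^{1/2}\|\nabla\phi_{xx}\|_2^{1/2}.
\]
So $\|\phi\|_X+\|W\|_\cA\lesssim n_1$. Each $\varphi\in\{\phi_x,W_2\}$ vanishes on one side of $R$. Integrating $\partial_x\partial_z\varphi^2$ gives
\begin{equation}\label{agmon}
\|\varphi\|_\infty^2\le2\|\varphi\|_2\|\varphi_{xz}\|_2+2\|\varphi\|_2^{1/2}\|\varphi_{xx}\|_2^{1/2}\|\varphi_z\|_2\lesssim n_0^{1/2}n_1^{3/2}.
\end{equation}
Since $\phi_z=(W_2+G_2-A_{21}\phi_x)/A_{22}$, we get $n_1\lesssim n_0+n_0^{1/4}n_1^{3/4}$. This proves \eqref{apriori} when $T=0$. A general $T$ is absorbed by means of
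\begin{equation}\label{interp}
\sup_z\|\phi(\cdot,z)\|_{H^2}^2\le2\|\phi\|_{L^2_zH^2_x}\|\phi_z\|_{L^2_zH^2_x}\lesssim\|\phi\|_2^{1/3}\|\phi\|_X^{5/3}.
\end{equation}

Next we show that $\cL_{\kappa I}$ is onto. The Lax--Milgram lemma gives a solution $\phi\in V$, and difference quotients in $x$ give $\nabla\phi\in L^2_zH^2_x$. By the first inequality in \eqref{agmon} and density, $\phi_x$ and $W_2$ are continuous and vanish at infinity. The formula for $\phi_z$ then shows that $\phi\in X$.

Finally, if $\cL$ is coercive, the operators on the segment from $\cL_{\kappa I}$ to $\cL$ are uniformly coercive. By \eqref{apriori} they are uniformly bounded below, and the method of continuity applies.
\end{proof}

\begin{lemma}\label{lem:fred}
If $w\in X_{\rm e}$, $\inf h_z>0$ and $0<\mu<\mucr$, then $\cF_w(w,\mu):X_{\rm e}\to Y_{\rm e}$ is Fredholm of index $0$. It is invertible when $w=0$.
\end{lemma}
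\begin{proof}
Take an even cutoff $\chi(x)\in[0,1]$ equal to $1$ on a long interval. By \eqref{tail}, the operator $\phi\mapsto\cL_A\phi-\mu\nu((1-\chi)\phi)$ is coercive, and hence invertible. The map $\phi\mapsto\nu(\chi\phi)$ is compact, by \eqref{interp} applied to $\chi\phi$ and Rellich's theorem. When $w=0$ we can take $\chi=0$.
\end{proof}

\section{Qualitative properties}\label{sec:qual}

\subsection{Velocity bound}

\begin{theorem}\label{thm:vel}
Every solitary wave with $0<\mu\le\mu_1$ satisfies $\mu h+\Lambda+|P|\le C$, where $C$ depends only on $\mu_1$ and universal constants.
\end{theorem}
\begin{proof}
Let $z\to1$ in \eqref{bern} and use $\Lambda\ge0$. This gives
\begin{equation}\label{top}
2\mu\,w(x,1)\le\kappa_*:=\operatorname*{ess\,liminf}_{z\to1}\kappa(z).
\end{equation}
Hence $\mu h\le H:=\mu_1+\kappa_1/2$, and \eqref{bern} gives $|\Lambda+2P|\le C_0$. It remains to bound $P$ from below.

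Rescale lengths by the factor $\mu$. Then $\Omega\subset\{0<y<H\}$, and $\mu$ is replaced by $1$ in \eqref{CR}. Let $q=\log(-P/C_0)$ where $P<-C_0$, and $q=0$ elsewhere, including above the surface. This function has bounded support and vanishes on the surface. Where $q>0$ we have $DP=-|P|Dq$ and $|P|\le\Lambda\le3|P|$.

Fix $k\ge0$ and $x_0\in\R$. Set $q_k=(q-k)_+$ and $e=\exp(-|x-x_0|/(6H))$. By \eqref{CR} and \eqref{jac}, the field $\Lambda^{-1}(DP+\varrho\mathbf e_2)$ is orthogonal to $D(eq_k)$. Therefore
\[
\frac13\int e|Dq_k|^2\le\frac1{6H}\int e\,q_k|Dq_k|+\frac{\rho_1}{C_0}\int e|Dq_k|.
\]
Poincar\'e's inequality on vertical lines gives $\int eq_k^2\le H^2\int e|Dq_k|^2$, so the first term on the right can be absorbed. Let $m(k)=\sup_{x_1}|\{q>k,\ |x-x_1|<1\}|$. We obtain
\[
\int e|Dq_k|^2\lesssim\int_{\{q>k\}}e\lesssim m(k).
\]
The embedding $H^1\subset L^4$ on $(x_0-1,x_0+1)\times(0,H)$ now yields $\ell^4m(k+\ell)\lesssim m(k)^2$ for $\ell>0$. Since $m(0)\le2H$, Lemma~\ref{lem:stamp} bounds $q$.
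\end{proof}

\subsection{Bounds on the Froude number}

\begin{theorem}\label{thm:F}
Every nontrivial monotone solitary wave with $0<\mu\le\mu_1$ satisfies $h\le C$ and $\mu\ge1/C$, where $C$ depends only on $\mu_1$ and universal constants.
\end{theorem}
\begin{proof}
Let $\ell=\min\{h(0,1),\kappa_0/(4\mu\rho_1)\}$ and $\chi(y)=(1-y/\ell)_+$. Consider the truncated flow force
\[
I(x)=\int_0^1\Big(\frac\kappa{h_z}+Ph_z\Big)\chi(h)\,dz .
\]
By \eqref{horiz}, and since $Ph_x$ vanishes at $z=0,1$,
\[
I'(x)=\int_0^1\frac\kappa{h_z}\,\partial_x[\chi(h)]\,dz .
\]
Theorem~\ref{thm:vel} bounds $\kappa/h_z\le\sqrt{\kappa\Lambda}$. For each $z$, the function $\chi(h)$ is monotone on $x>0$ with values in $[0,1]$. Hence $I(0)\le I(\infty)+C\le C$.

On the line $x=0$ we have $\kappa/h_z=\Lambda h_z$. By \eqref{bern}, $\Lambda+P\ge\kappa_0/2-\mu\rho_1y\ge\kappa_0/4$ for $y\le\ell$. So $I(0)\ge\kappa_0\ell/8$, and therefore $\ell\le C$. Thus either $h(0,1)\le C$ or $\mu\ge1/C$. In the second case, $\mu h\le C$ again gives $h\le C$.

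Finally we use the flow force at the crest, as in \cite{KP,CWW}. By Cauchy--Schwarz,
\begin{equation}\label{CS}
\sup_zw(x,z)^2\le h(x,1)\int_0^1\frac{w_z^2}{h_z}\,dz .
\end{equation}
Since $w(0,\cdot)\not\equiv0$, identity \eqref{ff} at $x=0$ gives $\kappa_0\le\mu\rho_1h(0,1)$. So $\mu\ge1/C$.
\end{proof}

Theorems~\ref{thm:vel} and \ref{thm:F} together prove Theorem~\ref{thm:bounds}. From now on we take $\mu_1=\kappa_1\ge\mucr$.

\subsection{Uniform decay}
Part (b) of the next lemma is a quantitative form of the nonexistence of monotone bores in \cite{CWW}. Part (c) uses the test function of \cite{W15,CWW}. No distance from stagnation is assumed.

\begin{lemma}\label{lem:decay}
Let $w$ be a monotone solution in $X$ with $\mu=\mucr-\ep^2\in(0,\mucr)$, $\ep>0$. Then
\[
\textup{(a)}\ \int_\Omega\Lambda|D\theta|^2\le C,\qquad
\textup{(b)}\ 0\le w\le\frac C{(1+|x|)^{1/3}},\qquad
\textup{(c)}\ \int_{|x|<1/(2\ep)}\sup_zw^2\,dx\le C'\ep,
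\]
where $C$ is universal and $C'$ depends only on the profiles.
\end{lemma}
\begin{proof}
We use repeatedly that $\int_\R|w_x(x,z)|\,dx=2w(0,z)\le C$, and that $(1+|w_x|)/h_z\le C$ by Theorem~\ref{thm:vel}.

(a) For $\zeta\in V$ of bounded support, \eqref{CR} and \eqref{jac} give
\begin{equation}\label{angle}
\int_\Omega\Lambda\,D\theta\cdot D\zeta=-\mu\int_\Omega\varrho\,\partial_1\zeta=\mu\iint\rho\,(w_x\zeta)_z=\mu\iint w_x\zeta\,d\nu\,dx .
\end{equation}
By density, the outer terms agree for $\zeta=\theta\in V$. Now use $|\theta|<\pi/2$.

(b) We have $f'(\xi)\cdot\xi=(2+\xi_2)|\xi|^2/(2(1+\xi_2)^2)$. Comparing \eqref{height} for $\zeta=w$ with the integral of \eqref{ff} over $\R$, we find
\[
\iint\kappa\,\frac{w_z^3}{h_z^2}=\iint\kappa\,\frac{(1+3h_z)w_x^2}{h_z^2}\le C\iint|w_x|\le C .
\]
To control the negative part of $w_z$, note that \eqref{f} and $Mw\ge0$ give $\kappa w_z\ge\kappa f_2\ge\tau$. By \eqref{tau}, $\tau=\int_h^\eta\Lambda\,\partial_1\theta\,dy$, so (a) gives $\iint\tau^2\le C$. Since $(w_z)_-\le1$ and $1/h_z\le C$, it follows that $\iint(w_z)_-^3/h_z^2\le C$. Hence $\iint|w_z|^3/h_z^2\le C$. By H\"older's inequality,
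\[
\sup_zw(x,z)^3\le h(x,1)^2\int_0^1\frac{|w_z|^3}{h_z^2}\,dz .
\]
So $\int_\R\sup_zw^3\,dx\le C$, and monotonicity gives (b).

(c) Take $\zeta=\chi\Phi$ in \eqref{height}, with $\chi=(1-\ep|x|)_+$. The equation for $\Phi$ and \eqref{f} give
\[
\iint\chi\kappa\Phi'\,\frac{w_x^2+(1+2h_z)w_z^2}{2h_z^2}=\ep^2\iint\chi w\Phi\,d\nu\,dx+\iint\chi'\kappa\Phi\,\frac{w_x}{h_z}\lesssim\ep .
\]
Now apply \eqref{CS}.
\end{proof}

\subsection{Uniform regularity}
As in \cite{ATu,Si}, the starting point is the estimate of Meyers.

\begin{lemma}\label{lem:reg}
Let $w$ be a solution in $X$ with $0<\mu\le\mucr$, $K^{-1}\le h_z\le K$ and $|w_x|\le K$. There are $\gamma\in(0,1)$ and $C$, depending only on $K$ and universal constants, such that
\begin{gather}
\|\nabla w\|_\infty+\|w_x\|_{C^\gamma}+\|\tau\|_{C^\gamma}+\sup_{x_0}\|\nabla w_x\|_{L^2(|x-x_0|<1)}\le C\|w\|_\infty,\label{reg1}\\
\|w\|_X\le C\|\nabla w\|_2 .\label{reg2}
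\end{gather}
\end{lemma}
\begin{proof}
Differentiating \eqref{height} shows that $w_x\in V$ solves
\begin{equation}\label{wx}
\cL_Aw_x=\mu\nu w_x,\qquad A=\kappa f''(\nabla w).
\end{equation}
The right side is represented by the field $(0,\mu Mw_x)$, which is bounded by $C\|w_x\|_\infty$. Reflect $w_x$ oddly across $z=0$ and evenly across $z=1$. Theorem~\ref{thm:ell}(a) then bounds $\nabla w_x$ in $L^r$ on unit squares by $C\|w_x\|_\infty$, for some $r>2$. The same bound holds for $\nabla\tau$, because $\tau_x=(A\nabla w_x)_2-\mu Mw_x$ and $\tau_z=-(A\nabla w_x)_1$. By Morrey's inequality, $\|w_x\|_{C^\gamma}+\|\tau\|_{C^\gamma}\lesssim\|w_x\|_\infty$.

The mean value theorem gives, for $t>0$,
\begin{equation}\label{mvt}
|\varphi_x(x,z)|\le t^\gamma\|\varphi_x\|_{C^\gamma}+2t^{-1}\sup_{|x'-x|\le t}|\varphi(x',z)| .
\end{equation}
Taking $\varphi=w$ and $t$ small, we get $\|w_x\|_\infty\lesssim\|w\|_\infty$. Next, by \eqref{f},
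\begin{equation}\label{wz}
w_z=\Big(\frac{1+w_x^2}{1-2(\tau+\mu Mw)/\kappa}\Big)^{1/2}-1,
\end{equation}
and the denominator is at least $K^{-2}$. This completes the proof of \eqref{reg1}. It also shows that $\nabla w$ is $C^\gamma$ in $x$, uniformly in $z$.

For \eqref{reg2}, we use the inequality $\iint\phi^2\,d\nu\,dx\le2\rho_1\|\phi\|_2\|\phi_z\|_2$ for $\phi\in V$. Testing \eqref{wx} with $w_x$, and its $x$-derivative with $w_{xx}$, gives
\[
\|\nabla w_x\|_2\lesssim\|w_x\|_2,\qquad\|\nabla w_{xx}\|_2\lesssim\|w_{xx}\|_2+\|\nabla w_x\|_4^2 .
\]
Let $\varphi^t$ be the mollification of $\varphi=\nabla w$ in $x$ at scale $t$. Then $\|\varphi-\varphi^t\|_\infty\lesssim t^\gamma$ and $\|\varphi^t_x\|_\infty\lesssim1/t$. Applying \eqref{GN} to $\varphi-\varphi^t$, we obtain
\[
\|\nabla w_x\|_4^2\lesssim t^\gamma\|\nabla w_{xx}\|_2+t^{-1}\|\nabla w_x\|_2 .
\]
For small $t$ this yields $\|\nabla w\|_{L^2_zH^2_x}\lesssim\|\nabla w\|_2$. That norm controls $\|w\|_\infty$, and hence $\|\nabla w\|_\infty$ by \eqref{reg1}.
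\end{proof}

\subsection{Nodal property}

\begin{lemma}\label{lem:nodal}
Let $w$ be a nontrivial monotone solution in $X$ with $0<\mu<\mucr$. Then $w_x<0$ for $x>0$, $0<z\le1$. Every solution sufficiently close to $(w,\mu)$ in $X_{\rm e}\times\R$ is monotone.
\end{lemma}
\begin{proof}
By \eqref{wx}, $-w_x$ is a nonnegative supersolution for $\cL_A$ on $x>0$. This remains true after even reflection across $z=1$. Theorem~\ref{thm:ell}(b) gives the strict sign.

Suppose that non-monotone even solutions $(w_n,\mu_n)$ converge to $(w,\mu)$. Let $\phi_n\in V$ be the multiple of $(\partial_xw_n)_+\mathbf 1_{x>0}$ with $\|\nabla\phi_n\|_2=1$. Testing \eqref{wx} with $\phi_n$ gives
\[
\iint A_n\nabla\phi_n\cdot\nabla\phi_n=\mu_n\iint\phi_n^2\,d\nu\,dx .
\]
Since $\partial_xw_n\to w_x$ uniformly, $\phi_n\to0$ a.e., and so in $L^2_\loc(\overline R)$ by Rellich's theorem. Hence $\int_{-L}^L\int\phi_n^2\,d\nu\,dx\to0$ for every $L$. Use ellipticity on $|x|<L$ and \eqref{tail} on $|x|>L$, with $L$ large. We find $\|\nabla\phi_n\|_2\to0$, a contradiction.
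\end{proof}

\section{Small-amplitude existence theory}\label{sec:small}

Throughout this section $\mu=\mucr-\ep^2$, and constants may depend on the profiles.

\begin{theorem}[Small-amplitude waves]\label{thm:small}
There is a continuous curve $\Cloc=\{(w^\ep,\mucr-\ep^2):0<\ep<\ep_*\}$ of nontrivial solutions in $X_{\rm e}$ with the following properties.
\begin{enumerate}[label=\normalfont(\alph*)]
\item $\|w^\ep\|_X\to0$ as $\ep\to0$.
\item $\cF_w:X_{\rm e}\to Y_{\rm e}$ is invertible along $\Cloc$.
\item Each $w^\ep$ is monotone.
\item Let $(w_n,\mucr-\ep_n^2)$ be nontrivial monotone solutions in $X$, with $0<\ep_n\to0$ and $\|\nabla w_n\|_\infty\to0$. Then $w_n=w^{\ep_n}$ for large $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: reduction.} For $\phi\in V$ put $a_\phi(x)=\int\kappa\Phi\phi\,dz$, and let $V_1=\{\phi:a_\phi=0\}$. Write $w=a\Phi+\omega$, with $a=a_w$ and $\omega\in V_1$. This splits $X$ into a copy of $H^3(\R)$ and $X\cap V_1$. The splitting is orthogonal for $\Lcr=\cF_w(0,\mucr)$, and Lemma~\ref{lem:SL} gives
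\begin{equation}\label{split}
\langle\Lcr w,w\rangle=\|a'\|_2^2+\langle\Lcr\omega,\omega\rangle,\qquad\langle\Lcr\omega,\omega\rangle\gtrsim\|\nabla\omega\|_2^2 .
\end{equation}
Let $N(\xi)=f'(\xi)-\xi=-(\xi_1\xi_2,\tfrac12\xi_1^2+\tfrac32\xi_2^2)+O(|\xi|^3)$. The height equation is equivalent to the pair
\begin{gather}
\langle\Lcr\omega,\zeta\rangle=-\ep^2\langle\nu w,\zeta\rangle-\iint\kappa N(\nabla w)\cdot\nabla\zeta\qquad(\zeta\in V_1),\label{LS1}\\
J'=\ep^2\int w\Phi\,d\nu+\int\kappa\Phi'N_2(\nabla w)\,dz,\qquad J:=a'+\int\kappa\Phi N_1(\nabla w)\,dz .\label{LS2}
\end{gather}
Define $\langle\Pi\phi,\zeta\rangle=\int a_\phi a_\zeta\,dx$. This functional is represented by the field $(0,a_\phi\int_z^1\kappa\Phi)$. By \eqref{split} and Lemma~\ref{lem:lin}, $\Lcr+\Pi:X\to Y$ is an isomorphism. For any right side in $Y$, the $V_1$-component of its preimage is the unique solution in $V_1$ of the linear problem in \eqref{LS1}.

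By the implicit function theorem, the small even solutions of \eqref{LS1} therefore form a graph $\omega=\omega(a,\ep^2)$, analytic near $0\in H^3_{\rm e}\times\R$. It satisfies $\|\omega\|_X\lesssim\|a\|_{H^3}(\|a\|_{H^3}+\ep^2)$. Equation \eqref{LS2} becomes
\begin{equation}\label{red}
-a''+B_1\ep^2a-\tfrac32B_2a^2=\cR(a):=B_3\big(\tfrac12a'^2-(aa')'\big)+\cR_3(a,\ep^2),
\end{equation}
where $B_1=\int\Phi^2\,d\nu>0$, $B_2=\int\kappa\Phi'^3>0$ and $B_3=\int\kappa\Phi^2\Phi'$. The map $\cR_3$ is analytic with values in $H^1$. It vanishes at $a=0$, and its Taylor series in $(a,\ep^2)$ starts at degree three. In particular,
\begin{equation}\label{Rest}
\|\cR(a)\|_{H^1}\lesssim\|a\|_{H^3}\|a'\|_{H^2}+\|a\|_{H^3}(\|a\|_{H^3}+\ep^2)^2 .
\end{equation}

\emph{Step 2: existence.} Let $S(x)=(B_1/B_2)\sech^2(\sqrt{B_1}\,x/2)$. Then $a_0(x)=\ep^2S(\ep x)$ solves \eqref{red} with $\cR=0$. We use the norm $\|b\|_\ep=\ep^{-7/2}\|\ep^2b-b''\|_{H^1}$ on $H^3$. We have $\|a_0\|_\ep\lesssim1$ and, by Plancherel's theorem,
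\begin{equation}\label{norms}
\|b\|_{H^3}\lesssim\ep^{3/2}\|b\|_\ep,\qquad\|b'\|_{H^2}\lesssim\ep^{5/2}\|b\|_\ep,\qquad\|b\|_\infty\lesssim\ep^2\|b\|_\ep .
\end{equation}
The operator $\cK=-\partial_x^2+B_1\ep^2-3B_2a_0$ has kernel spanned by the odd function $a_0'$, so it is invertible on even functions. By scaling, $b=\cK^{-1}r$ satisfies $\ep^2\|b\|_2+\ep\|b'\|_2\lesssim\|r\|_2$. The equation $\cK b=r$ then gives $\|b\|_\ep\lesssim\ep^{-7/2}\|r\|_{H^1}$.

With $a=a_0+b$, equation \eqref{red} reads
\begin{equation}\label{fix}
b=\cK^{-1}\big(\tfrac32B_2b^2+\cR(a_0+b)\big).
\end{equation}
On the ball $\|b\|_\ep\le1$, the map $b\mapsto\cK^{-1}\cR(a_0+b)$ and its derivative are $O(\ep^{1/2})$ in the norm $\|\cdot\|_\ep$. This follows from \eqref{norms} and the form of $\cR$. Also
\begin{equation}\label{quad}
\|\cK^{-1}(b\tilde b)\|_\ep\lesssim\ep^{-2}\big(\|b\|_\infty\|\tilde b\|_\ep+\|\tilde b\|_\infty\|b\|_\ep\big)\lesssim\|b\|_\ep\|\tilde b\|_\ep .
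\end{equation}
So there is a fixed $r_0>0$ such that, for small $\ep$, the right side of \eqref{fix} is a contraction of the even ball $\|b\|_\ep\le r_0$. Its fixed point has $\|b\|_\ep\lesssim\ep^{1/2}$. The resulting solution satisfies
\begin{equation}\label{asym}
\|w^\ep\|_X\lesssim\ep^{3/2},\qquad\|\nabla w^\ep-(0,a_0\Phi')\|_\infty\lesssim\ep^{5/2}.
\end{equation}
This proves (a) and shows that $w^\ep\neq0$. The contraction property makes the linearization of \eqref{red} injective. So $\cF_w$ is injective on $X_{\rm e}$, and (b) follows from Lemma~\ref{lem:fred}. Continuity in $\ep$ follows from the implicit function theorem and the uniqueness of the fixed point.

\emph{Step 3: monotonicity.} Let $\phi=b\Phi+\psi\in V$ vanish for $x\le0$, where $\psi\in V_1$. Put $\mathcal E=\|b'\|_2^2+\ep^2\|b\|_2^2+\|\nabla\psi\|_2^2$. From \eqref{split} and \eqref{asym},
\[
\langle\cF_w(w^\ep,\mu)\phi,\phi\rangle=\langle\cK b,b\rangle+\langle\Lcr\psi,\psi\rangle+O(\ep^{1/2})\,\mathcal E .
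\]
On $(0,\infty)$ the function $a_0'$ has one sign, so it is the Dirichlet ground state of $\cK$. By scaling, $\langle\cK b,b\rangle\gtrsim\|b'\|_2^2+\ep^2\|b\|_2^2$ whenever $\int ba_0'=0$. Thus, for small $\ep$, the form above is positive definite on a hyperplane.

Suppose that $w^\ep_x$ changed sign on $x>0$. By \eqref{wx}, the functions $(w^\ep_x)_\pm\mathbf 1_{x>0}$ would span a plane on which the form vanishes. This is impossible. Since $a(0)>0=a(\infty)$, the sign is negative, and (c) holds.

\emph{Step 4: uniqueness.} We drop the index $n$ and set $\delta=\|w\|_\infty\to0$. Let $e=e^{-\beta|x-x_0|}$, with $\beta>0$ small and fixed. Test \eqref{LS1} with $e\omega$, and its $x$-derivative with $e\omega_x$; both test functions lie in $V_1$. Lemma~\ref{lem:SL} and \eqref{reg1} give
\[
\iint e\,(|\nabla\omega|^2+|\nabla\omega_x|^2)\lesssim(\delta+\ep^2)^2\iint e\,(|\nabla w|^2+|\nabla w_x|^2)\lesssim(\delta+\ep^2)^2\delta^2 .
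\]
Hence
\begin{equation}\label{om}
\sup_x\|\nabla\omega(x,\cdot)\|_{L^2(0,1)}\lesssim(\delta+\ep^2)\delta .
\end{equation}
Since $\delta=\max_zw(0,z)$, it follows that $\delta$ is comparable to $a(0)>0$. At $x=0$, identity \eqref{ff} reads
\[
Q(\omega)+\ep^2\int w^2\,d\nu=\int\kappa\,\frac{w_z^3}{h_z}\,dz .
\]
Insert \eqref{om} and divide by $a(0)^2$. This gives $B_1\ep^2-B_2a(0)=O((a(0)+\ep^2)^2)$. Therefore $a(0)/\ep^2\to S(0)$ and $\delta\lesssim\ep^2$.

Now \eqref{LS2} and \eqref{om} give
\[
a'=J+O(\ep^4),\qquad J'=B_1\ep^2a-\tfrac32B_2a^2+O(\ep^6+a'^2),\qquad J(0)=0 .
\]
In particular $J'=O(\ep^4)$, so $a'=O(\ep^3)$ on $|x|\le L/\ep$ for each fixed $L$. By continuous dependence for ordinary differential equations, $\ep^{-2}a(\cdot/\ep)\to S$ locally uniformly. Since $a\ge0$ is monotone, $\|a-a_0\|_\infty=o(\ep^2)$.

Next we test \eqref{height} with $w$. By \eqref{split}, and after absorbing the terms $\delta(\|a'\|_2^2+\|\nabla\omega\|_2^2)$,
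\[
\|a'\|_2^2+\ep^2\|a\|_2^2+\|\nabla\omega\|_2^2\lesssim\int a^3\lesssim L\ep^5+(S(L)+o(1))\,\ep^2\|a\|_2^2 .
\]
For $L$ large, the left side is therefore $O(\ep^5)$. By \eqref{reg2}, $\|w\|_X\lesssim\ep^{3/2}$. Hence $\omega=\omega(a,\ep^2)$ and \eqref{red} holds. That equation gives $\|a''\|_{H^1}\lesssim\ep^3$, so $\|a'\|_{H^2}\lesssim\ep^{5/2}$. Then \eqref{Rest} gives $\|\cR(a)\|_{H^1}\lesssim\ep^4$. Finally, \eqref{fix} and \eqref{quad} show that $b=a-a_0$ satisfies $\|b\|_\ep\le o(1)\|b\|_\ep+O(\ep^{1/2})$. So $b$ is the fixed point of Step 2.
\end{proof}

\section{Large-amplitude existence theory}\label{sec:large}

\subsection{Compactness}
Let $\mathscr U=\{w\in X_{\rm e}\setminus\{0\}:\inf h_z>0\}$.

\begin{lemma}\label{lem:cpt}
Let $(w_n,\mu_n)\in\mathscr U\times(0,\mucr)$ be monotone solutions with $\|\partial_zh_n\|_\infty$ bounded. Then a subsequence either lies on $\Cloc$ or converges in $X\times\R$ to a point of $\mathscr U\times(0,\mucr)$.
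\end{lemma}
\begin{proof}
By Theorem~\ref{thm:vel} and \eqref{vel}, Lemma~\ref{lem:reg} applies with a fixed $K$. By Theorem~\ref{thm:F} we may assume that $\mu_n\to\mu\in(0,\mucr]$.

Suppose that $\mu=\mucr$. Lemma~\ref{lem:decay}(c), the uniform Lipschitz bound and monotonicity give $\|w_n\|_\infty\to0$. Then \eqref{reg1} and Theorem~\ref{thm:small}(d) place the tail of the sequence on $\Cloc$.

Now suppose that $\mu<\mucr$. By Lemma~\ref{lem:decay}(b), $w_n\to0$ as $|x|\to\infty$, uniformly in $n$. By \eqref{mvt} the same is true of $\partial_xw_n$, and then of $\tau_n=\partial_x\int_z^1\kappa f_1(\nabla w_n)$. By \eqref{reg1} and the Arzel\`a--Ascoli theorem, all three converge uniformly on $R$ along a subsequence. So \eqref{wz} shows that $\nabla w_n$ converges in $L^\infty(R)$ and is uniformly small for large $|x|$. Testing \eqref{height} with $w_n$ and using \eqref{tail} bounds $\|\nabla w_n\|_2$. By \eqref{reg2}, $\|w_n\|_X$ is bounded.

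The difference $\phi=w_n-w_m$ solves
\[
\cL_{\bar A}\phi-\mu_n\nu\phi=(\mu_n-\mu_m)\nu w_m,\qquad\bar A=\kappa\int_0^1f''(\nabla w_m+t\nabla\phi)\,dt .
\]
Testing with $\phi$ and using \eqref{tail} gives $\|\nabla\phi\|_2\lesssim\|\nabla\phi\|_\infty+|\mu_n-\mu_m|$. The matrices $\bar A$ satisfy the hypotheses of Lemma~\ref{lem:lin} uniformly, so $(w_n)$ is Cauchy in $X$. Its limit is nonzero by the implicit function theorem, because $\cF_w(0,\mu)$ is invertible.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:cww} with $\lambda=\mucr-\mu\in(0,\mucr)$ and the open set $\mathscr U$. Its hypotheses are supplied by Lemma~\ref{lem:fred} and Theorem~\ref{thm:small}. We obtain a curve $\C$ that extends $\Cloc$, and (b) follows. The set of $s$ for which $w(s)$ is monotone is nonempty and closed, and it is open by Lemma~\ref{lem:nodal}. This proves (c). Part (d) follows from Theorems~\ref{thm:vel} and \ref{thm:F} and Lemma~\ref{lem:decay}(b).

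For (a), let $s_n\to\infty$ be any sequence along which $\|h_z\|_\infty$ is bounded. The curve eventually avoids $\Cloc$, so by Lemma~\ref{lem:cpt} a subsequence converges in $\mathscr U\times(0,\mucr)$. This has two consequences. First, the loss of compactness alternative cannot occur, since a bound on $\mathcal N(s_n)$ bounds $\|h_z\|_\infty$. So $\mathcal N(s)\to\infty$. Second, no such sequence $s_n$ can exist, since $\mathcal N$ would be bounded along its convergent subsequence. Thus
\begin{equation}\label{blow}
\|h_z(s)\|_\infty\to\infty\qquad\text{as }s\to\infty .
\end{equation}
Since $c-u=F\sqrt{gd}\,U/h_z$ and $F$ is bounded, this proves (a).

For (e), we first show that $\partial_x^jw\in X$ for all $j$. Suppose this is known up to order $j$, and let $\phi=\partial_x^{j+1}w\in V$. Differentiating \eqref{height} shows that $\cL_A\phi$ is the sum of $\mu\nu\phi$ and a functional whose field is built from $\nabla\partial_x^iw$, $i\le j$. The latter lies in $Y$. So does $\nu\phi$, since it is represented by $\rho\,(-\partial_x^jw_z,\phi)$. By Lemma~\ref{lem:lin} and uniqueness in $V$, we get $\phi\in X$. Hence all streamlines are smooth. By \eqref{bern} and \eqref{vert}, all the functions $\partial_x^jw$ and $\partial_x^jP$ are bounded and Lipschitz.

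Now consider a closed layer on which $\kappa,\rho\in C^{k,\alpha}$. Suppose that all $\partial_x^jw$ and $\partial_x^jP$ are $C^{i,\alpha}$ there, for some $i\le k$. Solving \eqref{vel}--\eqref{bern} for $h_z$, and then \eqref{vert} for $P_z$, shows that they are all $C^{i+1,\alpha}$. By induction $h,P\in C^{k+1,\alpha}$, and so $\bu\in C^{k,\alpha}$. Each step of this argument depends continuously on $s$.
\end{proof}

\subsection{The limiting wave}
We now work in the half-plane $\{y\ge0\}$. Let $Z(x,y)$ be the label of the streamline through $(x,y)$. Above the surface we set $Z=1$ and $\varrho=P=0$, and we put $\mathring P(y)=0$ for $y>1$. Then
\[
\bu=U(Z)(\partial_2Z,-\partial_1Z),
\]
so the functions $Z$ are uniformly Lipschitz along $\C$. They are nondecreasing in $y$ and in $|x|$. Since $|\bu_2|\,dy=U|w_x|\,dz$, Lemma~\ref{lem:decay}(b) gives
\begin{equation}\label{far}
|Z-\min(y,1)|\le C(1+|x|)^{-1/3},\qquad\int_{|x|>L}|\bu_2|\le CL^{-1/3}.
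\end{equation}

\begin{lemma}\label{lem:P}
The pressures on $\C$ have a common modulus of continuity. Moreover, $P-\mathring P(y)\to0$ as $|x|\to\infty$, uniformly in $y$ and $s$.
\end{lemma}
\begin{proof}
By \eqref{CR} and Lemma~\ref{lem:decay}(a), $DP$ is uniformly bounded in $L^2$ on unit discs. Fix a center in $\{y\ge0\}$. Let $\mathcal B_r$ and $\Gamma_r$ be the parts of the disc and of the circle of radius $r$ that lie in $\{y\ge0\}$. For $t<1$, integration in polar coordinates gives some $r\in(t,\sqrt t)$ with $\operatorname{osc}_{\Gamma_r}P\lesssim|\log t|^{-1/2}$. It therefore suffices to prove that
\begin{equation}\label{almost}
\sup_{\mathcal B_r}(\pm P)\le k_0+Cr^{1/3},\qquad k_0:=\max_{\Gamma_r}(\pm P).
\end{equation}

For $k\ge k_0$, let $\phi=(\pm P-k)_+$ on $\mathcal B_r$ and $\phi=0$ elsewhere. If $\mathcal B_r$ meets $\{y\ge\eta\}$, then so does $\Gamma_r$, and $k_0\ge0$. So $\phi$ vanishes on and above the surface. Let $\chi=\min(\phi/\ell,1)$, where $\ell>0$. Apply \eqref{jac} to $\theta$ and $\int_0^\phi\min(t'/\ell,1)\,dt'$. With \eqref{CR}, this gives
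\[
\int\chi\Lambda|D\theta|^2=-\mu\int\chi\varrho\,\partial_1\theta=\mu\int\Theta\,\partial_1\chi,\qquad\Theta(x,y):=\int_0^x\varrho\,\partial_1\theta\,dx' .
\]
Each horizontal section of $\Omega$ is an interval centered at $x=0$, and $\varrho$ is monotone on each half of it. By the second mean value theorem, $|\Theta|\le\pi\rho_1$.

Let $G(k)$ be the integral of $|DP|$ over $\mathcal B_r\cap\{\pm P>k\}$, and let $m(k)$ be the measure of this set. The embedding $W^{1,1}\subset L^2$ applied to $\chi$ gives $m(k+\ell)^{1/2}\lesssim G(k)/\ell$. Using \eqref{CR} and $m\le\pi$, we find
\[
\int_{\{\phi>\ell\}}|DP|^2\lesssim\int\chi\Lambda|D\theta|^2+m(k+\ell)\lesssim G(k)/\ell .
\]
By Cauchy--Schwarz, $G(k+\ell)\lesssim(G(k)/\ell)^{3/2}$. Since $G(k_0)\lesssim r$, Lemma~\ref{lem:stamp} gives \eqref{almost}.

For the second claim, take any waves on $\C$ and translate them by $x_n$, where $|x_n|\to\infty$. Along a subsequence, $\mu_n\to\mu$ and the pressures converge locally uniformly to some $P_*$. It vanishes for $y>1$, by Lemma~\ref{lem:decay}(b). By \eqref{far}, the vertical momentum equation becomes $\partial_2P_*=-\mu\rho(y)$ for $y<1$. So $P_*=\mathring P$.
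\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
\emph{Step 1: convergence.} We pass to subsequences freely. We have $\mu_n\to\mu\in(0,\mucr]$. By \eqref{far} and Lemma~\ref{lem:P}, $Z_n\to Z$ and $P_n\to P$ uniformly. By monotonicity and Helly's theorem, $\eta_n\to\eta$ pointwise and $\varrho_n\to\varrho$ a.e. On $\{y\ge\eta(x)\}$ we have $Z=1$ and $P=0$.

Let $E\subset[0,1]$ be a null set containing $0$, $1$ and all discontinuities of $\rho$ and $U$. Put $\mathcal S=Z^{-1}(E)$. Then $DZ=0$ a.e.\ on $\mathcal S$. The gradients $DZ_n$ converge weak-$*$ to $DZ$, and each component has a fixed sign on each quadrant. Hence $DZ_n\to0$ in $L^1$ on bounded subsets of $\mathcal S$.

At a point outside $\mathcal S$, formula \eqref{bern} shows that $\Lambda_n$ converges to
\begin{equation}\label{Lam}
\Lambda_*=\kappa(Z)+2\mathring P(Z)-2\mu\rho(Z)(y-Z)-2P .
\end{equation}
If $\Lambda_*=0$ there, then $\bu_n\to0$ at that point. If $\Lambda_*>0$, then for large $n$ a fixed disc about the point lies in $\Omega_n$, and $\Lambda_n$ is bounded below on it. By Lemma~\ref{lem:decay}(a), $\theta_n$ is bounded in $H^1$ on that disc. Countably many such discs cover $\{\Lambda_*>0\}\setminus\mathcal S$, so we may assume that $\theta_n$ converges a.e.\ on this set.

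Altogether, $\bu_n\to\bu=U(Z)(\partial_2Z,-\partial_1Z)$ a.e.\ and boundedly, and $\varrho|\bu|^2=\Lambda_*$ a.e.\ outside $\mathcal S$. So the limit solves \eqref{euler}, and it inherits the symmetry and the bounds.

By \eqref{bern} and Lemma~\ref{lem:P}, $|\bu_n|-U(Z_n)\to0$ in $\Omega_n$ as $|x|\to\infty$, uniformly in $n$. Combine this with \eqref{far}, $\bu_{n,1}\ge0$ and the a.e.\ continuity of $\rho$ and $U$. It follows that far translates of the $n$th wave tend to the upstream flow in $L^1_\loc$, uniformly in $n$. The same is therefore true of the limit.

It remains to prove stagnation and supercriticality. In Steps 2 and 3 we suppose, for a contradiction, that $\bu_1\ge\delta>0$ a.e.\ in $\Omega$.

\emph{Step 2: the speed stays bounded below.} We have $\partial_2Z\gtrsim\delta$ a.e.\ in $\Omega$. Since $Z$ is continuous, $Z(x,\cdot)$ increases at this rate until it reaches $1$, for every $x$. Its inverse $h$ is thus Lipschitz on $\overline R$, and $h_n\to h$ pointwise for $z<1$. Also $h(x,1)=\eta(x)$ for a.e.\ $x$. By monotonicity, this equality holds for all $x\ne0$, and $h(0,1)\le\eta(0)$.

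Suppose that $h(0,1)<\eta(0)$. Let $\mathcal I$ be a nondegenerate compact segment in $\{0\}\times(h(0,1),\eta(0))$. It is a limit of segments above the surface, so $Z_n\to1$ and $P_n\to0$ uniformly on $\mathcal I$. By \eqref{bern} and \eqref{top}, a.e.\ on $\mathcal I$,
\[
\kappa(Z_n)(\partial_2Z_n)^2=\Lambda_n\ge\kappa_*-2\mu(y-1)-o(1)\ge2\mu(\eta(0)-y)-o(1).
\]
So $\partial_2Z_n$ is bounded below on $\mathcal I$, which contradicts $Z_n\to1$.

Hence $h_n\to h$ at every point of $\overline R$. The convergence is uniform, because $h$ is continuous, the $h_n$ are monotone in $z$ and $|x|$, and the decay is uniform. By \eqref{bern}, the functions $\Lambda_n$ then converge in $L^\infty(R)$ to $\Lambda_*(x,h(x,z))$. This limit is at least $\delta^2$ a.e., because $(x,z)\mapsto(x,h)$ is bi-Lipschitz. So $\Lambda_n\ge\delta^2/2$ for large $n$.

\emph{Step 3: the slope stays bounded.} Since $\bu$ is bounded and $\bu_1\ge\delta$, the limiting flow angle satisfies $\|\theta\|_\infty<k_0$ for some $k_0<\pi/2$. Let $m_n(k)=|\{\theta_n>k\}|$. We claim that $m_n(k_0)\to0$. On bounded sets this follows from $\bu_n\to\bu$ and $\eta_n\to\eta$. For large $|x|$ it follows from \eqref{far}, since $|\bu_{n,2}|\gtrsim\delta$ where $\theta_n>k_0$.

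For $k\ge k_0$, the function $\zeta=(\theta_n-k)_+$ has bounded support in $\{x<0\}$ and vanishes on the bed. By \eqref{angle} and Step 2, $\int|D\zeta|^2\lesssim\int|D\zeta|$. Hence $\int|D\zeta|\lesssim m_n(k)$. By monotonicity, each point of $\Omega_n$ is joined within $\Omega_n$ to the line $x=0$ by a horizontal segment, and to the bed by a vertical one. Bound $\zeta$ by integrating along each segment, and multiply the two bounds. This gives
\[
\ell^2m_n(k+\ell)\le\int\zeta^2\le\int|\partial_1\zeta|\int|\partial_2\zeta|\lesssim m_n(k)^2 .
\]
By Lemma~\ref{lem:stamp} and symmetry, $|\theta_n|\le k_0+Cm_n(k_0)^{1/2}=k_0+o(1)$. Together with Step 2, this bounds $\bu_{n,1}=|\bu_n|\cos\theta_n$ from below, contradicting \eqref{blow}. Therefore $\essinf_\Omega\bu_1=0$.

\emph{Step 4: supercriticality.} Suppose that $\mu=\mucr$. By Lemma~\ref{lem:decay}(c) and monotonicity, $\sup_zw_n(x,z)\to0$ for every $x\ne0$. Then $\eta=1$ a.e.\ and $Z=\min(y,1)$. So $\bu=(U(y),0)$ a.e.\ in $\Omega$, which contradicts Step 3.
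\end{proof}

\appendix
\section{Quoted results}\label{app}

\begin{theorem}\label{thm:ell}
Let $A$ be a bounded, measurable, uniformly positive definite symmetric matrix field on a planar domain.
\begin{enumerate}[label=\normalfont(\alph*)]
\item \textup{(Meyers \cite{Me})} There are $r>2$ and $C$, depending only on the ellipticity constants, such that every $H^1$ solution of $\nabla\cdot(A\nabla\phi-G)=0$ in a unit disc $B_1$ satisfies
\[
\|\nabla\phi\|_{L^r(B_{1/2})}\le C\big(\|\phi\|_{L^2(B_1)}+\|G\|_{L^r(B_1)}\big).
\]
\item \textup{(\cite[Theorem 8.18]{GT})} A continuous nonnegative $H^1_\loc$ solution of $\nabla\cdot(A\nabla\phi)\le0$ on a connected open set is either positive or identically zero.
\end{enumerate}
\end{theorem}

\begin{lemma}[{Stampacchia \cite[Lemma II.B.1]{KS}}]\label{lem:stamp}
Let $m\ge0$ be nonincreasing on $[k_0,\infty)$. Suppose that $m(k+\ell)\le C\ell^{-a}m(k)^b$ for all $k\ge k_0$ and $\ell>0$, where $a>0$ and $b>1$. Then $m(k)=0$ for $k>k_0+C'm(k_0)^{(b-1)/a}$, where $C'$ depends only on $C,a,b$.
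\end{lemma}

\begin{theorem}[{Chen, Walsh, Wheeler \cite[Theorem 6.1]{CWW}}]\label{thm:cww}
Let $\mathcal X,\mathcal Y$ be Banach spaces. Let $\mathscr U\subset\mathcal X$ be open with $0\in\partial\mathscr U$, and let $\mathscr I=(0,\lambda_1)$. Suppose that $\mathcal G:\mathscr U\times\mathscr I\to\mathcal Y$ is real analytic and that $\mathcal G_w$ is Fredholm of index $0$. Let $\Cloc=\{(\tilde w(\lambda),\lambda):0<\lambda<\lambda_*\}$ be a continuous curve of zeros along which $\mathcal G_w$ is invertible, with $\tilde w(\lambda)\to0$ as $\lambda\to0$.

Then $\Cloc$ extends to a continuous curve of zeros $(w(s),\lambda(s))$, $0<s<\infty$. This curve has local real-analytic reparameterizations and lies outside $\Cloc$ for all large $s$. With
\[
\mathcal N(s)=\|w(s)\|+\frac1{\dist(w(s),\partial\mathscr U)}+\lambda(s)+\frac1{\dist(\lambda(s),\partial\mathscr I)},
\]
one of the following holds.
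\begin{enumerate}[label=\normalfont(\roman*)]
\item \textup{(Blowup)} $\mathcal N(s)\to\infty$ as $s\to\infty$.
\item \textup{(Loss of compactness)} There is a sequence $s_n\to\infty$ such that $\mathcal N(s_n)$ is bounded but $w(s_n)$ has no convergent subsequence.
\end{enumerate}
\end{theorem}

\begin{thebibliography}{CWW25}
\bibitem[AW19]{AW} A. Akers and S. Walsh, Solitary water waves with discontinuous vorticity, \emph{J. Math. Pures Appl.} 124 (2019).
\bibitem[Ami84]{Am} C. J. Amick, Semilinear elliptic eigenvalue problems on an infinite strip with an application to stratified fluids, \emph{Ann. Scuola Norm. Sup. Pisa} 11 (1984).
\bibitem[AT81]{ATo} C. J. Amick and J. F. Toland, On solitary water-waves of finite amplitude, \emph{Arch. Ration. Mech. Anal.} 76 (1981).
\bibitem[AT86]{ATu} C. J. Amick and R. E. L. Turner, A global theory of internal solitary waves in two-fluid systems, \emph{Trans. Amer. Math. Soc.} 298 (1986).
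\bibitem[CW16]{CW} R. M. Chen and S. Walsh, Continuous dependence on the density for stratified steady water waves, \emph{Arch. Ration. Mech. Anal.} 219 (2016).
\bibitem[CWW18]{CWW} R. M. Chen, S. Walsh and M. H. Wheeler, Existence and qualitative theory for stratified solitary water waves, \emph{Ann. Inst. H. Poincar\'e C} 35 (2018).
\bibitem[CWW25]{CWW25} R. M. Chen, S. Walsh and M. H. Wheeler, Extreme internal waves: gravity currents and overturning fronts, arXiv:2511.05329.
\bibitem[CKV86]{CKV} M. Chipot, D. Kinderlehrer and G. Vergara Caffarelli, Smoothness of linear laminates, \emph{Arch. Ration. Mech. Anal.} 96 (1986).
\bibitem[CWZ26]{CWZ} J. Chu, Z. Wang and Y. Zhang, Large-amplitude steady solitary water waves with general vorticity, arXiv:2603.19699.
\bibitem[EKLM19]{EKLM} J. Escher, P. Knopf, C. Lienstromberg and B.-V. Matioc, Stratified periodic water waves with singular density gradients, arXiv:1911.13046.
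\bibitem[FMW26]{FMW} Y. Fan, Y. Mao and Q. Wang, Bifurcation and nodal structure of periodic gravity waves with a density jump, arXiv:2611.35781.
\bibitem[FH54]{FH} K. O. Friedrichs and D. H. Hyers, The existence of solitary waves, \emph{Comm. Pure Appl. Math.} 7 (1954).
\bibitem[GT01]{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
\bibitem[HN17]{HN} F. Hamel and N. Nadirashvili, Shear flows of an ideal fluid and elliptic equations in unbounded domains, \emph{Comm. Pure Appl. Math.} 70 (2017).
\bibitem[KP74]{KP} G. Keady and W. G. Pritchard, Bounds for surface solitary waves, \emph{Proc. Cambridge Philos. Soc.} 76 (1974).
\bibitem[KS80]{KS} D. Kinderlehrer and G. Stampacchia, \emph{An Introduction to Variational Inequalities and Their Applications}, Academic Press, 1980.
\bibitem[KL23]{KL} V. Kozlov and E. Lokharu, Global bifurcation and highest waves on water of finite depth, \emph{Arch. Ration. Mech. Anal.} 247 (2023).
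\bibitem[KLW21]{KLW} V. Kozlov, E. Lokharu and M. H. Wheeler, Nonexistence of subcritical solitary waves, \emph{Arch. Ration. Mech. Anal.} 241 (2021).
\bibitem[Mey63]{Me} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).
\bibitem[Sin21]{Si} D. Sinambela, Large-amplitude solitary waves in two-layer density stratified water, \emph{SIAM J. Math. Anal.} 53 (2021); arXiv:2012.00142.
\bibitem[Tur81]{Tu} R. E. L. Turner, Internal waves in fluids with rapidly varying density, \emph{Ann. Scuola Norm. Sup. Pisa} 8 (1981).
\bibitem[Var09]{Va} E. Varvaruca, On the existence of extreme waves and the Stokes conjecture with vorticity, \emph{J. Differential Equations} 246 (2009).
\bibitem[Whe13]{W13} M. H. Wheeler, Large-amplitude solitary water waves with vorticity, \emph{SIAM J. Math. Anal.} 45 (2013).
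\bibitem[Whe15]{W15} M. H. Wheeler, The Froude number for solitary water waves with vorticity, \emph{J. Fluid Mech.} 768 (2015).
\end{thebibliography}
\end{document}
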